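\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\Hilb}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sone}{\mathbb{S}^1}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\mathbf{s}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Vir}{Vir}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
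\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{\huge An Ornstein theorem for conformal nets and invertible boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The local algebras of all chiral Conformal Field Theories are isomorphic, and their vacuum states are approximately conjugate. We determine when they are exactly conjugate. For two completely rational conformal nets, there is a vacuum preserving isomorphism between the algebras of a half-line if and only if the central charges are equal. This is the analogue, for the modular flows of rational CFTs, of Ornstein's isomorphism theorem for Bernoulli flows. In terms of defects, any two such theories with the same central charge are joined by an invertible, scale invariant boundary. In contrast with the constructions of \cite{BKLR16} and \cite{DeGi18}, no common subtheory of finite index or of discrete type is needed, and no relation between the superselection sectors.
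\end{abstract}

%%%
\section{Introduction}
%%%

A \emph{boundary} between two Quantum Field Theories is a way of representing them on one Hilbert space, so that the observables of the first theory on the left commute with those of the second theory on the right. In the algebraic approach, boundaries have been constructed from a subtheory which is common to the two sides. Bischoff, Kawahigashi, Longo and Rehren \cite{BKLR16} treat extensions of finite index. Del Vecchio and Giorgetti \cite{DeGi18} reach discrete extensions of infinite index, and ask what can be done beyond discreteness. The question is forced on us as soon as we take two unrelated chiral Conformal Field Theories (CFTs) with the same central charge $c>1$. They share the Virasoro net, but this inclusion is typically not discrete, and nothing larger is known to be common to both.

In this article we consider the existence problem for boundaries which keep the vacuum and its scale invariance, and which are \emph{invertible}, in the sense that the two sides are each other's commutant. We show that for completely rational nets the central charge is the only obstruction. Equivalently (Theorem \ref{thm:main}), \emph{the pair formed by a local algebra and the vacuum state is classified, up to isomorphism, by the central charge}.

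Let us put this statement in context. The local algebra alone remembers nothing of the model, being the injective factor of type $III_1$ \cite{Haa87}. Any two normal states on it are approximately unitarily conjugate \cite{CoSt78}, a fact which has been interpreted as universality of vacuum entanglement \cite{LSWW24}. Exact conjugacy is a problem in ergodic theory, because a state preserving isomorphism intertwines the modular flows. The vacuum is an ergodic state, as is the generic state of a type $III_1$ factor \cite{MaVa23}, so there is no centralizer to work with. The modular flow is the translation flow of the net at positive temperature, cf.\ \cite{CLTW12}, and the natural invariant is its dynamical entropy \cite{CNT87}. This was computed for quasi-free systems by Neshveyev \cite{Nes01}. See also \cite{CMF26}, where $c$ is read off from the modular flow together with the local structure.

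In classical ergodic theory, entropy is a complete invariant for Bernoulli shifts and flows by the work of Ornstein \cite{Orn70}, \cite{Orn73}. The corresponding problem for the Connes-St{\o}rmer shifts of the hyperfinite $II_1$ factor has just been solved by Nicoara and Popa \cite{NiPo26}, with a conjugacy that preserves Cartan subalgebras. On the other hand, entropy does not classify quantum K-systems in general \cite{GoNe98}. In our situation there is no trace, no invariant abelian subalgebra and no tensor factorization into sites, and the theories need not be free. We are not aware of an earlier isomorphism theorem in this setting.

In Section \ref{sec:setting} we state the theorem and collect some tools. The central charge enters the construction only in Section \ref{sec:typeI}. There we cut a long interval out of the thermal line and close it into a circle, using the two-interval subfactor of \cite{KLM01}. This gives type $I$ factors which almost split off the vacuum, and whose density matrices depend asymptotically on $c$ alone.

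In Section \ref{sec:scattering} we couple the two theories by a local interaction and consider the transmitted part of the scattering. We prove that a generic limit of such transmission maps is an isomorphism. The use of Baire's theorem follows the approach of Burton and Rothstein \cite{BuRo77} to Ornstein theory. The required density statement occupies Sections \ref{sec:blocks} to \ref{sec:proof}. We first imitate a given interaction by a unitary which converts a long block of one theory into the other. We then build clocks out of thermal fluctuations, in order to trigger this unitary by a time independent interaction. Blocks and clocks play the roles of the block codes and markers of \cite{Orn70}, \cite{KeSm79}. Section \ref{sec:consequences} contains the converse implication, which reduces to \cite{Nes01}, and some consequences.

%%%
\section{Vacuum states on a half-line}\label{sec:setting}
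%%%

A \textbf{conformal net} $\{\A\}$ will be a non-trivial, irreducible, local, diffeomorphism covariant net of von Neumann algebras on $\Sone=\RR\cup\{\infty\}$, in its vacuum representation $(\Hilb,\Omega)$, with vacuum state $\omega$ and central charge $c$. It is \textbf{completely rational} \cite{KLM01} if it is split and strongly additive, and its two-interval subfactor has finite index $\mu$.

\begin{theorem}\label{thm:main}
Let $\{\A\}$, $\{\B\}$ be completely rational conformal nets. The following are equivalent
\begin{itemize}
\item[$(1)$] $c_\A=c_\B$.
\item[$(2)$] There is an isomorphism $\Phi:\B(\RR_+)\to\A(\RR_+)$ such that $\omega_\A\circ\Phi=\omega_\B$.
\item[$(3)$] There is a unitary $U:\Hilb_\B\to\Hilb_\A$ which intertwines the dilations, such that $U\Omega_\B=\Omega_\A$ and $U\B(\RR_\pm)U^*=\A(\RR_\pm)$.
\end{itemize}
\end{theorem}

The equivalence of $(2)$ and $(3)$ follows from uniqueness of the GNS construction, Haag duality and the Bisognano-Wichmann property. In $(3)$, the nets $\{\A\}$ and $\{U\B U^*\}$ have the same vacuum and dilations, and $\A(\RR_-)'=U\B(\RR_+)U^*$. This is the invertible boundary.

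A diffeomorphism $\gamma$ of $\Sone$, always orientation preserving, induces an automorphism $\alpha_\gamma$ of $B(\Hilb)$, whose restriction to $\A(K)$ depends only on $\gamma|_K$. The implementers of the diffeomorphisms supported in $K$ generate $\Vir(K)\subset\A(K)$. Restriction to the cyclic subspace of $\Omega$ identifies this subnet with $\{\Vir_c\}$, compatibly with diffeomorphisms and vacuum states. We call an operator or a number \textbf{universal} if it can be defined within $\{\Vir_c\}$.

Let $I_0:=\RR_+$ and $\M:=\A(I_0)$. From now on we label the point $e^{2\pi x}\in I_0$ by its \textbf{thermal coordinate} $x\in\RR$, and $\A(s,t)$ refers to this coordinate. The modular group is $\sigma_t^\omega=\tau_{-t}$, where $\tau_t$ is the translation by $t$. Every interval carries such a coordinate by M\"obius covariance. If $T(v)$ is the stress-energy tensor smeared with a compactly supported vector field $v(x)\partial_x$, then by the explicit two-point function its variance in $\omega$ is a positive multiple of
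\begin{equation}\label{eq:TT}
\int|\hat v(k)|^2\,\frac{k(k^2+4\pi^2)}{1-e^{-k}}\,dk.
\end{equation}
Let $\Delta$, $J$ be the modular data of $(\M,\Omega)$. For $a\in\M$, $\xi\in\Hilb$ we write
$$\xi a:=Ja^*J\xi,\qquad \|a\|_2:=\|a\Omega\|,\qquad \delta(a):=\|a\Omega-\Omega a\|,$$
and $\|a\|_\varphi:=\varphi(a^*a)^{1/2}$ for other states $\varphi$. The letter $C$ denotes constants which may change from line to line.

\begin{lemma}\label{lem:cluster}
If $a\in\A(-\infty,s)\vee J\A(-\infty,s)J$ and $b\in\A(s+d,\infty)\vee J\A(s+d,\infty)J$ with $d>0$, then
$$|\omega(ab)-\omega(a)\omega(b)|\leq e^{-2\pi d}\big(\|a\Omega\|\,\|a^*\Omega\|\,\|b\Omega\|\,\|b^*\Omega\|\big)^{1/2}.$$
\end{lemma}

\begin{proof}
We have $a\in\A(K)$, $b\in\A(\tilde K)'$ for intervals $K\subset\tilde K$ at inner distance $2\pi d$. By \cite[Prop.\ 3.1]{BDL07}, $\Delta_{\tilde K}^{1/4}\Delta_K^{-1/4}$ is equal to $e^{-2\pi dL_0}$ up to M\"obius unitaries. Hence it has norm at most $e^{-2\pi d}$ on $\Omega^\perp$. Now use $\|\Delta_K^{1/4}a\Omega\|^2\leq\|a\Omega\|\|a^*\Omega\|$, and the same for $b$.
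\end{proof}

We refer to Lemma \ref{lem:cluster} as \emph{clustering}. The next estimates hold for every von Neumann algebra with a faithful normal state, with absolute constants.

\begin{lemma}\label{lem:tools}
\begin{itemize}
\item[$(i)$] $\delta(a^*)=\delta(a)$, $\delta(ab)\leq\delta(a)\|b\|+\|a\|\delta(b)$ and $\|ba\|_2\leq\|b\|_2\|a\|+\|b\|\delta(a)$. If $u$ is unitary, then $\delta(u)^2\leq\|\omega\circ\Ad_u-\omega\|\leq2\delta(u)$.
\item[$(ii)$] $\|\tau_t(a)-a\|_2\leq C(1+|t|)\delta(a)$, and $\delta(a)\leq C\sup_{|t|\leq1}\big(\|\tau_t(a)-a\|_2+\|\tau_t(a^*)-a^*\|_2\big)$.
\item[$(iii)$] $\|[D\varphi:D\omega]_t-1\|_2\leq C(1+|t|)\|\varphi-\omega\|^{1/2}$ for every faithful normal state $\varphi$.
\item[$(iv)$] $\|F(a)\Omega-\Omega F(b)\|\leq\Lip(F)\|a\Omega-\Omega b\|$ for normal operators $a,b$ and Lipschitz $F$.
\end{itemize}
\end{lemma}

\begin{proof}
$(i)$ is immediate, together with the Powers-St{\o}rmer inequality. The first part of $(ii)$, and $(iii)$, follow from $|\lambda^{it}-1|\leq C(1+|t|)|\lambda^{1/2}-1|$ applied to the (relative) modular operator. For the second part of $(ii)$ we may assume $a=a^*$. By the KMS condition, $\delta(a)^2=2\int_{\lambda<1}(1-\lambda^{1/2})^2d\nu(\lambda)$, where $\nu$ is the spectral measure of $\Delta$ in $a\Omega$. This is at most $C\int_0^1\|\tau_t(a)-a\|_2^2\,dt$. For $(iv)$, use the joint spectral measure of the left action of $a$ and the right action of $b$.
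\end{proof}

We shall use two deep results on factors of type $III_1$ with separable predual.

\begin{theorem}\label{thm:III1}
$(i)$ \emph{\cite{CoSt78}}. The unitary orbit of a normal state is norm dense in the normal states.

$(ii)$ \emph{\cite{Haa87}}. If the factor is injective and $\omega$ is a faithful normal state, then for every element $a$ and every $\eps>0$ the scalar $\omega(a)1$ is in the $\sigma$-weakly closed convex hull of the $uau^*$ with $u$ unitary and $\delta(u)\leq\eps$.
\end{theorem}

%%%
\section{Type $I$ factors which almost split the vacuum}\label{sec:typeI}
%%%

\begin{proposition}\label{prop:typeI}
Let $\{\A\}$, $\{\B\}$ be completely rational with $c_\A=c_\B$. For every $\eps_0>0$ there is $\ell$ such that, for all sufficiently large $L$, there are type $I$ factors
$$\A(\ell,L-\ell)\subset\R_\A\subset\A(-\ell,L+\ell),\qquad\B(\ell,L-\ell)\subset\R_\B\subset\B(-\ell,L+\ell)$$
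with the following properties
\begin{itemize}
\item[$(i)$] $\omega_\A$ is within $\eps_0$ of a product state on $\M=\R_\A\otimes(\R_\A'\cap\M)$, and likewise for $\{\B\}$.
\item[$(ii)$] There is an isomorphism $\phi:\R_\A\to\R_\B$ such that $\|\omega_\B\circ\phi-\omega_\A|_{\R_\A}\|\leq\eps_0$.
\end{itemize}
\end{proposition}

We work with $\{\A\}$, making the same geometric choices for both nets. The idea is to cut the line at $0$ and $L$, and to reglue it into a circle and a shorter line. We first describe the junction in a way which does not depend on $L$.

Fix intervals $I_1,I_2\subset\Sone$ with disjoint closures, each with a thermal coordinate. For $1\leq r\leq\infty$, let $K_r$ be the interval from the point $r$ of $I_1$ to the point $-r$ of $I_2$. Let $\tilde K_r$ be the interval from the point $r$ of $I_2$ to the point $-r$ of $I_1$. Choose a diffeomorphism $f$ which maps $(1,\infty)\subset I_1$ and $(-\infty,-1)\subset I_2$ into $I_0$ preserving the coordinates. Choose $\tilde f$ in the same way, with $I_1$ and $I_2$ exchanged. By the split and type $III$ properties, there is a unitary $Z:\Hilb\to\Hilb\otimes\Hilb$ such that
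$$Za\tilde aZ^*=\alpha_f(a)\otimes\alpha_{\tilde f}(\tilde a),\qquad a\in\A(K_1),\quad\tilde a\in\A(\tilde K_1).$$
By Haag duality,
$$\E_r:=\big(\A(K_r)\vee\A(\tilde K_\infty)\big)'=Z^*\big(\A(-r,r)\otimes\M\big)Z.$$
The type $III_1$ factor $\E:=\E_\infty$ contains $\A(I_1)\vee\A(I_2)\cong\A(I_1)\otimes\A(I_2)$ with index $\mu$, and the inclusion is irreducible by strong additivity. Let $E$ be the conditional expectation. We have two faithful normal states of $\E$,
$$\psi:=(\omega\otimes\omega)\circ\Ad_Z,\qquad\chi:=(\omega|_{\A(I_1)}\otimes\omega|_{\A(I_2)})\circ E.$$

For $L\geq20$, choose a diffeomorphism $\gamma_L$ which maps $x\in I_1$ to $x\in I_0$ for $x\leq L/3$, and $x\in I_2$ to $x+L\in I_0$ for $x\geq-L/3$. Put $\beta_L:=\alpha_{\gamma_L}$. Then $\beta_L(\E_r)=\A(r,L-r)'\cap\M$ for $r\leq L/3$. Identify $\Sone$ with the \emph{loop} $\RR/L\ZZ$, whose translations are generated by $H_L:=\frac{2\pi}{L}L_0$. Let $f_L$ be the diffeomorphism given by $x\mapsto x\bmod L$ on $(-L/3,L/3)\subset I_0$, and by $\gamma_Lf^{-1}\bmod L$ on $f(K_1)$. The two prescriptions agree on the overlap. We get an isomorphism
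$$\Theta_L:=(\alpha_{f_L}\otimes\id)\circ\Ad_Z\circ\beta_L^{-1}:\M\to B(\Hilb)\otimes\M.$$
It transplants $\A(1,L-1)$ to the arc $(1,L-1)$ of the loop. On $\E_r$, $r\leq L/3$, the map $\Theta_L\beta_L$ is $\Ad_Z$ followed by the transplantation of the first tensor factor to the arc $(-r,r)$. The type $I$ factor $\R_L:=\Theta_L^{-1}(B(\Hilb)\otimes1)$ lies between $\A(1,L-1)$ and $\A(-1,L+1)$, and we regard $H_L$ as affiliated with it. The weight
$$\psi_L:=\big(\Tr(e^{-H_L}\,\cdot\,)\otimes\omega\big)\circ\Theta_L$$
is normal, semifinite and faithful. Its modular group translates both the loop and the line. In particular $\sigma_t^{\psi_L}\beta_L=\beta_L\sigma_t^\psi$ on $\E_r$ if $r+|t|\leq L/3$.

\begin{lemma}\label{lem:cocycle}
We have $[D\chi:D\psi]_t\in\E_{1+|t|}$, and there are real numbers $\kappa_L$ such that
$$[D\omega:D\psi_L]_t=e^{it\kappa_L}\beta_L\big([D\chi:D\psi]_t\big),\qquad|t|\leq L/20.$$
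The differences $\kappa_{L'}-\kappa_L$ are universal.
\end{lemma}

\begin{proof}
Let $c_t:=[D\omega:D\psi_L]_t$. Since $\sigma^\omega_{-t}$ and $\sigma^{\psi_L}_{-t}$ agree on $\A(1+|t|,L-1-|t|)$, we have $\beta_L^{-1}(c_t)\in\E_{1+|t|}$. Consider the automorphism $\Ad_{\beta_L^{-1}(c_t)}\circ\,\sigma_t^\psi$ of $\E$. On the algebra of $(-\infty,L/3-|t|)\subset I_1$ it equals $\beta_L^{-1}\sigma_t^\omega\beta_L$. On the algebra of $(1+2|t|,\infty)\subset I_1$ it equals $\sigma_t^\psi$. In both cases it is the translation by $-t$, hence this holds on $\A(I_1)$, and similarly on $\A(I_2)$. It therefore agrees with $\sigma_t^\chi$ on an irreducible subfactor, so $\beta_L^{-1}(c_t)$ and $[D\chi:D\psi]_t$ differ by a phase. By the cocycle identities the phase is a continuous local character of $t$.

For $L'>L$, the diffeomorphism $\gamma:=\gamma_{L'}\gamma_L^{-1}$ preserves $I_0$, and is a translation on each side of $[L/3,2L/3]$. Moreover $\Theta_{L'}\alpha_\gamma\Theta_L^{-1}=\alpha_{\bar\gamma}\otimes\id$, where $\bar\gamma:=f_{L'}f_L^{-1}$. For $|t|\leq1$, the first part of the proof and the chain rule give
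$$e^{it(\kappa_{L'}-\kappa_L)}c_t=[D\omega\alpha_\gamma:D\psi_{L'}\alpha_\gamma]_t=u_t\,c_t\,u_t',$$
where $u_t:=[D\omega\alpha_\gamma:D\omega]_t$ and $u'_t:=e^{-itH_L}\alpha_{\bar\gamma}^{-1}(e^{itH_{L'}})$. Both implement diffeomorphisms supported in $[L/3-1,2L/3+1]$. Hence they belong to the Virasoro algebra of this interval and commute with $c_t$. Both are universal. For $u'_t$ this is clear from the formula. For $u_t$ it holds because $\omega$ and $\omega\alpha_\gamma$ are invariant under the vacuum expectation onto $\Vir(I_0)$. Thus $e^{it(\kappa_{L'}-\kappa_L)}=u_tu'_t$ is universal.
\end{proof}

\begin{lemma}\label{lem:domination}
For fixed $r<\infty$ and $L\to\infty$ we have, uniformly in $a\in\E_r$ with $0\leq a\leq1$,
$$\omega(\beta_L(a))\leq\mu\,\chi(a)+o(1).$$
\end{lemma}

\begin{proof}
By the Pimsner-Popa inequality, $a\leq\mu E(a)$. The operator $E(a)$ commutes with the algebras of $(r,\infty)\subset I_1$ and $(-\infty,-r)\subset I_2$. By strong additivity, $\beta_L(E(a))\in\A(-\infty,r)\otimes\A(L-r,\infty)$. These algebras decrease to $\A(-\infty,r)\otimes\CC$, on which the normal functional $\omega-\omega\otimes\omega$ vanishes. By weak compactness of the unit ball, the norms of its restrictions tend to zero.
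\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:typeI}]
Let $\eps>0$. By Theorem \ref{thm:III1} and Kaplansky density, there are $\ell\geq1$, which we take to be the same for both nets, and a unitary $w\in Z^*(\A(-\ell,\ell)\otimes\A(-\ell,\ell))Z$ such that $\chi':=\chi\circ\Ad_w$ satisfies $\|\chi'-\psi\|\leq\eps$. The unitary $w_L:=\beta_L(w)$ belongs to $\A(-\ell,L+\ell)$ and commutes with $\A(\ell,L-\ell)$. We set $\R_\A:=w_L\R_Lw_L^*$, and study $\R_L$ in the state $\omega':=\omega\circ\Ad_{w_L}$. In this proof $X\approx0$ means $\lim_{\eps\to0}\limsup_{L\to\infty}|X|=0$, locally uniformly in $t$.

Put $e_t:=[D\chi':D\psi]_t=w^*[D\chi:D\psi]_t\,\sigma_t^\psi(w)\in\E_{\ell+|t|}$. For large $L$, the previous lemmas give
\begin{equation}\label{eq:prime}
[D\omega':D\psi_L]_t=e^{it\kappa_L}\beta_L(e_t),\qquad\omega'(\beta_L(a))\leq\mu\chi'(a)+o(1)\leq\mu\psi(a)+\mu\eps+o(1),
\end{equation}
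for $a\in\E_r$, $0\leq a\leq1$. By Lemma \ref{lem:tools}, $\|e_t-1\|_\psi=\|e_t^*-1\|_\psi\approx0$.

\smallskip
\emph{Step 1: $\omega'$ is almost a product.} Let $b\in\M$ be a unitary with $\delta(b)\leq\eps$, and $\tilde b:=Z^*(1\otimes b)Z\in\E_1$. Then $\sigma_t^{\omega'}(\beta_L(\tilde b))=\beta_L(e_t\sigma_t^\psi(\tilde b)e_t^*)$ and
$$\|e_t\sigma_t^\psi(\tilde b)e_t^*-\tilde b\|_\psi\leq2\|e_t-1\|_\psi+C(1+|t|)\eps.$$
The same holds for $b^*$. By (\ref{eq:prime}) and Lemma \ref{lem:tools} applied to $\omega'$, we get $\|\omega'\circ\Ad_{\beta_L(\tilde b)}-\omega'\|\approx0$ uniformly in $b$. So the state $\omega'\Theta_L^{-1}$ is almost invariant under $\id\otimes S$, uniformly for $S$ in the convex hull $\mathcal S_\eps$ of these $\Ad_b$.

By Theorem \ref{thm:III1} $(ii)$ and Hahn-Banach, $\inf_{S\in\mathcal S_{\eps'}}\|\varphi\circ S\|=0$ for every $\eps'>0$ and every $\varphi\in\M_*$ with $\varphi(1)=0$. Composing $k$ such maps with $\eps'=\eps/k$, we can make $k$ given functionals small at once with an element of $\mathcal S_\eps$. Approximating $\omega'\Theta_L^{-1}$ by finite sums of product functionals, we conclude that
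\begin{equation}\label{eq:product}
\|\omega'\Theta_L^{-1}-\Tr(\rho\,\cdot\,)\otimes\omega\|\approx0,
\end{equation}
where $\rho$ is the density matrix of $\omega'|_{\R_L}$. This proves $(i)$.

\smallskip
\emph{Step 2: the spectrum of $\rho$.} The cocycle of the product state in (\ref{eq:product}) with respect to $\psi_L$ is $\rho^{it}e^{itH_L}$. By the chain rule, (\ref{eq:prime}), (\ref{eq:product}) and Lemma \ref{lem:tools} $(iii)$,
\begin{equation}\label{eq:coupling}
\Tr(\rho^{1+it}e^{it(H_L-\kappa_L)})-1\approx0.
\end{equation}
Let $\lambda_1\geq\lambda_2\geq\dots>0$ be the eigenvalues of $\rho$. Pick the $i$-th eigenvector with probability $\lambda_i$, and then measure $H_L-\kappa_L$. This couples the law $m$ of $-\log\lambda_i$ with the law $\nu$ of $H_L-\kappa_L$ in $\omega'$. By (\ref{eq:coupling}) the difference of the two variables tends to zero in probability. Hence $\|(m-\nu)*k_0\|_{L^1}\approx0$, where $k_0(x):=e^{-x}1_{x>0}$. On the other hand $(m*k_0)(x)=e^{-x}\#\{i:\lambda_i>e^{-x}\}$, so that, cf.\ \cite{HaSt90},
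$$\sum_i|\lambda_i^\A-\lambda_i^\B|=\|(m^\A-m^\B)*k_0\|_{L^1}.$$
Matching eigenvectors, $(ii)$ will follow if we show that, for fixed $\eps$,
\begin{equation}\label{eq:locallimit}
\lim_{L\to\infty}\|(\nu^\A-\nu^\B)*k\|_{L^1}=0
\end{equation}
for every probability density $k$. By approximation we may assume that $\hat k$ is supported in some $[-t_0,t_0]$. Write $\hat\nu(t)=e^{-it\kappa_L}\omega'(e^{itH_L})$.

\smallskip
\emph{Step 3: $|\hat\nu(t)|\leq C/(1+|t|\sqrt L)$ for $|t|\leq t_0$.} Fix a non-scalar $b\in\A(0,1)$ which is smooth for $\tau$. The continuous function $t\mapsto t^{-1}(\tau_t(b)-b)\Omega$ has no zeros on $\RR$, by clustering. By compactness and the Reeh-Schlieder property, there are $c_0>0$ and a finite subset of $\A(0,1)$ such that, for each $|t|\leq t_0$, one of its elements $b'$ satisfies
$$|g(t)-g(0)|\geq c_0|t|,\qquad g(t):=\omega(\tau_t(b)Jb'J).$$
Let $Y_t:=\sum_j\big(\tau_{j+t}(b)J\tau_j(b')J-g(t)\big)$, summed over the $N$ integers $j\in[L/3,2L/3]$. For large $L$ this operator commutes with $w_L$. The vector $\xi:=w_L^*\Omega$ represents $\omega'$, and $\|Y_t\xi\|,\|Y_t^*\xi\|\leq C\sqrt N$ by clustering. Since $e^{itH_L}\in\M$ translates $\tau_j(b)$ by $t$, we have
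$$e^{itH_L}Y_0-Y_te^{itH_L}=N(g(t)-g(0))\,e^{itH_L}.$$
Taking expectations in $\xi$ proves the claim.

\smallskip
\emph{Step 4: times of order $L^{-1/2}$.} Let $v_L$ be a vector field supported in $(\ell,L-\ell)$ and equal to $1$ on $[\ell+1,L-\ell-1]$, with fixed profiles at the two ends. For $|t|\leq1$, its flow differs from the translation of the loop by a diffeomorphism supported in $[-\ell-2,\ell+2]$ and independent of $L$. Choose universal implementers $b_t$ of the latter, tending strongly to $1$ as $t\to0$. Then $e^{itH_L}=\zeta_L(t)e^{itT(v_L)}b_t$ with a universal phase $\zeta_L(t)$. For $t=s/\sqrt L$ with $s$ fixed, the first inequality in (\ref{eq:prime}) gives $\|b_t-1\|_{\omega'}\to0$. Hence
$$\hat\nu(t)=e^{-it\kappa_L}\zeta_L(t)\,\omega(e^{itT(v_L)})+o(1).$$
By Lemma \ref{lem:cocycle}, $\kappa_L^\A-\kappa_L^\B$ is constant, so $\hat\nu^\A(s/\sqrt L)-\hat\nu^\B(s/\sqrt L)\to0$. By Step 3, Plancherel's theorem and dominated convergence,
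\begin{equation}\label{eq:L2}
\|(\nu^\A-\nu^\B)*k\|_{L^2}=o(L^{-1/4}).
\end{equation}
By (\ref{eq:TT}) the variance of $T(v_L)$ is $O(L)$, so $\liminf_L|\hat\nu^\A(s/\sqrt L)|^2\geq1-Cs^2$. Thus the symmetrization of $\nu^\A$ is tight on the scale $\sqrt L$. Hence, for every $\eta>0$ and large $L$, the density $\nu^\A*k$ has mass at least $1-\eta$ on an interval of length $C_\eta\sqrt L$. On this interval the two densities are $o(1)$ apart in $L^1$, by (\ref{eq:L2}) and Cauchy-Schwarz. Since both have total mass one, (\ref{eq:locallimit}) follows.
\end{proof}

%%%
\section{Transmission maps}\label{sec:scattering}
%%%

Until the end of Section \ref{sec:proof}, the nets $\{\A\}$ and $\{\B\}$ are completely rational with $c_\A=c_\B$. Let $\N:=\B(I_0)$ and $\{\C\}:=\{\A\otimes\B\}$. The symbols $\omega,\Omega,\tau,\Delta$ now refer to $\M\otimes\N$. An operator is called \emph{local} if it belongs to some $\C(-r,r)$, $r<\infty$.

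Consider the unital completely positive maps $\Phi:\N\to\M$ such that $\omega\Phi=\omega$ and $\tau_t\Phi=\Phi\tau_t$. They are automatically normal. We identify $\Phi$ with the contraction $U_\Phi:\Hilb_\B\to\Hilb_\A$, $y\Omega\mapsto\Phi(y)\Omega$. In the weak operator topology these maps form a compact metrizable space.

Let $V=V^*\in\C(-r,r)$, $H:=-\log\Delta$ and $\tau_t^V:=\Ad_{e^{it(H+V)}}$. By Araki's perturbation theory \cite[Sec.\ 5.4.1]{BrRo97}, $\tau^V_{-t}$ is the modular group of a faithful normal state $\omega^V$, and $\|\omega^V-\omega\|\to0$ as $\|V\|\to0$. We have
\begin{equation}\label{eq:dyson}
\tau_t^V=\tau_t\circ\Ad_{G_t},\qquad\dot G_t=i\tau_{-t}(V)G_t,\qquad G_0=1,
\end{equation}
and $G_t\in\C(-r-t,r)$ for $t\geq0$. For local $a$, the operator $\tau^V_{-t}\tau_t(a)$ is eventually constant as $t\to\pm\infty$. This defines the M{\o}ller morphisms $\pi_\pm$, which satisfy $\tau^V_t\pi_\pm=\pi_\pm\tau_t$. Note that $\pi_+(a)=a$ if $a$ is localized to the right of $V$, and $\pi_-(a)=a$ if $a$ is localized to the left of $V$. Since $\tau_t(a)\to\omega(a)1$ weakly, we have $\omega^V\pi_\pm=\omega$. So $\pi_\pm$ extend to normal embeddings of $\M\otimes\N$.

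\begin{definition}\label{def:transmission}
The \textbf{transmission map} of $V$ is $\Phi_V:=\pi_+^{-1}\circ E_V\circ\pi_-|_\N$, where $E_V$ is the $\omega^V$-preserving conditional expectation onto $\pi_+(\M)$. Equivalently,
$$\omega(x^*\Phi_V(y))=\omega^V(\pi_+(x)^*\pi_-(y)),\qquad x\in\M,\quad y\in\N.$$
We denote by $\mathcal T$ the closure of the set of all transmission maps.
\end{definition}

The expectation exists by Takesaki's theorem, and $\Phi_V$ is a map of the kind considered above.

\begin{proposition}\label{prop:density}
Let $V=V^*$ be local, let $\mathcal X\subset\M$, $\mathcal Y\subset\N$ be finite sets of local contractions, and let $\eps>0$. There is a local self-adjoint $V'$ such that, for all $x\in\mathcal X$, $y\in\mathcal Y$,
$$|\omega(x^*\Phi_{V'}(y))-\omega(x^*\Phi_V(y))|<\eps,\qquad\|U_{\Phi_{V'}}y\Omega\|>\|y\|_2-\eps.$$
The same holds with the second condition replaced by $\|U_{\Phi_{V'}}^*x\Omega\|>\|x\|_2-\eps$.
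\end{proposition}

The proof is given in the next three sections. We first deduce the implication $(1)\Rightarrow(2)$ of Theorem \ref{thm:main}, in a stronger form.

\begin{theorem}\label{thm:generic}
The isomorphisms of $\N$ onto $\M$ form a residual subset of $\mathcal T$.
\end{theorem}

\begin{proof}
For a local contraction $y\in\N$ and $\eps>0$, the condition $\|U_\Phi y\Omega\|>\|y\|_2-\eps$ defines an open subset of $\mathcal T$. It is dense by Proposition \ref{prop:density}, and the same is true of the corresponding condition on $U_\Phi^*$. By separability and Baire's theorem, $U_\Phi$ is unitary for $\Phi$ in a dense $G_\delta$. For such $\Phi$, the positive operator $\Phi(y^*y)-\Phi(y)^*\Phi(y)$ is annihilated by $\omega$ for every $y\in\N$. So $\Phi$ is a homomorphism, and it is injective. Its range is invariant under the modular group and has $\Omega_\A$ as a cyclic vector, hence it is $\M$.
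\end{proof}

%%%
\section{Block unitaries}\label{sec:blocks}
%%%

Fix $V,\mathcal X,\mathcal Y$ as in Proposition \ref{prop:density}, all localized in $(-r,r)$. In what follows $x\in\mathcal X$, $y\in\mathcal Y$, and we write $x_t:=\tau_t(x)$, $y_t:=\tau_t(y)$, $\Gamma(x,y):=\omega(x^*\Phi_V(y))$.

The interaction $V$ turns $y$ into an operator which involves both theories. We remove the dependence on $\{\B\}$ by exchanging each block of $\{\B\}$ with the preceding block of $\{\A\}$.

\begin{lemma}\label{lem:block}
For every $\eta>0$ there are arbitrarily large $L$, a unitary $u\in\C(0,L)$ with $\delta(u)\leq\eta$, and a finite union of intervals $\Sigma\subset[r,L-r]$ of measure at least $(1-\eta)L$, such that
$$uy_tu^*\in\A(0,L),\qquad|\omega(x_t^*\,uy_tu^*)-\Gamma(x,y)|\leq\eta,\qquad t\in\Sigma.$$
\end{lemma}

\begin{proof}
Fix an integer $n>2/\eta$, and let $\eps$ be small compared with $(\eta/n)^2$. By Theorem \ref{thm:III1} there are $r_1\geq r$ and a unitary $a\in\C(-r_1,r_1)$ with $\|\omega\circ\Ad_a-\omega^V\|\leq\eps$. For $t_1>0$ put
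$$v:=\tau_{-t_1}(a)\,G_{t_1}a^*\in\C(-t_1-r_1,r_1).$$
Then $\tau_{t_1}\Ad_v=\Ad_a\tau^V_{t_1}\Ad_{a^*}$, so $\|\omega\circ\Ad_v-\omega\|\leq2\eps$. If $-t_1+2r_1\leq t\leq-2r_1$, then $y_t$ lies to the left and $x_{t+t_1}$ to the right of both $a$ and $V$. Hence
$$\omega(x_t^*\,vy_tv^*)=\omega\circ\Ad_a\big(\pi_+(x_{t+t_1})^*\pi_-(y_{t+t_1})\big),$$
which is within $\eps$ of $\Gamma(x,y)$.

Apply Proposition \ref{prop:typeI} with accuracy $\eps$ and a large length $L_1$. Take $t_1=L_1-2\ell-2r_1$, and translate $v$ into $\C(\ell,L_1-\ell)\subset\R_\A\otimes\R_\B$. For $k=0,\dots,n$, let $\R_\A^k,\R_\B^k,v_k$ be the translates by $\ell+k(L_1+2\ell)$, and set $L:=(n+1)(L_1+2\ell)$. Let $S_k\in\R_\A^{k-1}\otimes\R_\B^k$ be the unitary which flips these two type $I$ factors by means of $\phi$. By Proposition \ref{prop:typeI}, $\|\omega\circ\Ad_{S_k}-\omega\|\leq C\eps$. Define
$$u:=S_1v_1\,S_2v_2\cdots S_nv_n,$$
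so that $\delta(u)\leq Cn\sqrt\eps$. Let $\Sigma$ be the union, over $k=1,\dots,n$, of the translates of the above range of $t$ which correspond to $v_k$. It has the required measure if $L_1$ is large.

For $t$ in the $k$-th piece we have $x_t\in\R_\A^k$, $y_t\in\R_\B^k$, and $y_t$ commutes with the factors of $u$ of index larger than $k$. Thus $uy_tu^*=\Ad_{w}(v_ky_tv_k^*)$ with $w:=S_1v_1\cdots v_{k-1}S_k$. Each $S_j$ replaces $\R_\B^j$ by $\R_\A^{j-1}$, so this operator belongs to $\R_\A^0\vee\dots\vee\R_\A^k$. Finally $w$ commutes with $\R_\A^k$, hence $\omega(x_t^*uy_tu^*)=\omega\circ\Ad_w(x_t^*v_ky_tv_k^*)$. This is within $Cn\eps$ of $\Gamma(x,y)$.
\end{proof}

Now apply the lemma with $\eta=N^{-2}$, multiply $N$ adjacent translates of the resulting unitary, and put $P:=NL$. Letting $N\to\infty$ and renaming, we obtain a sequence of unitaries $u\in\C(0,P)$, with $P\to\infty$, and sets $\Sigma\subset[0,P]$ of measure $P-o(P)$, such that $L=o(P)$ and
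\begin{equation}\label{eq:superblock}
\delta(u)=o(1),\qquad uy_tu^*\in\A(t-L,t+L),\qquad\omega(x_t^*uy_tu^*)=\Gamma(x,y)+o(1),\qquad t\in\Sigma.
\end{equation}

From now on $o(1)$ refers to this sequence. It is uniform in all position and time variables, but not in an accuracy parameter $\eta$ to be introduced below. We write $X\approx0$ if $\lim_{\eta\to0}\limsup_{P\to\infty}|X|=0$. A bounded family of operators is called \textbf{centralizing} if $\delta(\cdot)=o(1)$ on it. For centralizing contractions $g,g'$ and any $y'\in\N$ we have
\begin{equation}\label{eq:conj}
\|gy_tg^*-g'y_tg'^*\|_2\leq(1+\|y'\|)\|g-g'\|_2+2\|y\Omega-\Omega y'\|+o(1).
\end{equation}
Indeed, $gy_tg^*\Omega=g\,y_t\Omega\,g^*+o(1)$, and one compares the two factors separately. The vectors $\Omega y'$ are dense in $\Hilb_\B$. So the left hand side is $\approx0$, or $o(1)$, whenever $\|g-g'\|_2$ is.

%%%
\section{Clocks}\label{sec:clocks}
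%%%

The unitary $u$ is almost invariant under bounded translations. We need a substitute which is almost invariant under translations by a small fraction of $P$. To obtain it, we let the position of the block be determined by observables of $\{\A\}$.

Fix a self-adjoint contraction $q\in\A(0,1)$ with
$$\omega(q)=0,\qquad\int\omega(q\,\tau_t(q))\,dt>0.$$
Such an operator exists. Indeed, by (\ref{eq:TT}) the integral is positive for the centered operator $T(v)$ when $\int v\neq0$. By clustering and dominated convergence, it remains positive for a centered spectral truncation of $T(v)$. For a local $b$ and a compactly supported $g$, write $b(g):=\int g(t)\tau_t(b)\,dt$. By clustering,
\begin{equation}\label{eq:smear}
\|b(g)\|_2\leq C\|b\|\,\|g\|_{L^2},\qquad b\in\A(-1,2),\quad\omega(b)=0.
\end{equation}

Let $\eta$ be small, $p\geq\eta^{-100}$ and $\lambda:=p\eta^{-8}$. Call \emph{cells} the intervals $[jp^{1/4},(j+1)p^{1/4}-p^{1/8}]$, $j\in\ZZ$, which are contained in $[0,\lambda]$. Let $g_0(t):=\lambda^{-1/2}e^{2\pi it/p}1_{[0,\lambda]}(t)$. Let $g$ vanish outside the cells, and be equal on each cell to the value of $g_0$ at its left endpoint. Then $\|g-g_0\|_{L^2}\leq Cp^{-1/16}$. The contributions of different cells commute, so
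$$W:=q(g)\in\A(0,\lambda+1)$$
is a normal operator.

Choose a smooth $F\geq0$ on $\CC$, with mean $1$ on every circle around $0$, such that $F-1$ has compact support, $F\leq C/\eta$ and $\Lip(F)\leq C\eta^{-3}$. We also require that on the annulus $\eta\leq|\zeta|\leq1/\eta$ it vanishes unless $|\arg\zeta|\leq\pi\eta$. It suffices to interpolate radially between $1$ and a bump function of the argument.

\begin{definition}
A \textbf{clock} of period $p$ and accuracy $\eta$ is a translate of $W$, together with the commuting positive operators
$$F_s:=p^{-1}F(e^{-2\pi is/p}\,W),\qquad\int_0^pF_s\,ds=1.$$
\end{definition}

\begin{lemma}\label{lem:clock}
We have $\delta(W)\leq Cp^{-1/16}$, $\omega(F_s)\leq2/p$ and
\begin{equation}\label{eq:clock}
p\,\|\tau_t(F_s)-F_{s+t}\|_2+p\,\delta(F_s)\leq C\big(\eta\sqrt{|t|/p}+p^{-1/32}\big).
\end{equation}
The spectral measure of $W$ in $\omega$ gives mass at most $C\eta$ to the complement of the annulus.
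\end{lemma}

\begin{proof}
By (\ref{eq:smear}), the operator $\tau_t(W)-e^{-2\pi it/p}W$ and its adjoint have $\|\cdot\|_2$-norm at most $C(\sqrt{|t|/\lambda}+p^{-1/16})$. Lemma \ref{lem:tools} $(ii)$ and $(iv)$ give the bound on $\delta(W)$ and (\ref{eq:clock}). Note that $p^{-1/32}\leq\eta$. So $p\,\omega(F_s)$ has mean $1$ and oscillation at most $C\eta$.

For the last statement, $\re W$ is a sum over the cells of centered commuting operators of norm at most $p^{-1/4}$. Their variances add up to at least a positive constant, by the choice of $q$. By clustering, the characteristic function of $\re W$ is the product of theirs, up to an error $\lambda e^{-p^{1/8}}\leq\eta$. A Taylor expansion of each factor gives $|\omega(e^{is\re W})|\leq e^{-s^2/C}+\eta$ for $|s|\leq1/\eta$. Integrating against a Fej\'er kernel, the event $|\re W|\leq\eta$ has probability at most $C\eta$. The event $|W|\geq1/\eta$ is controlled by Chebyshev's inequality.
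\end{proof}

\begin{lemma}\label{lem:onestep}
Let $a$ be a contraction localized to the left of a clock, at distance at least $2p$. Then $a':=\int_0^pF_s\tau_s(a)\,ds$ satisfies $|\omega(a')-\omega(a)|\leq C\eta$ and
\begin{align}
\|\tau_t(a')-a'\|_2&\leq C\big(\sqrt{|t|/p}+p^{-1/32}\big),\qquad|t|\leq p,\label{eq:coherent}\\
\|a'\|_2^2&\geq\|a\|_2^2-C\eta-\sup_{|t|\leq\eta p}\|\tau_t(a)-a\|_2^2.\label{eq:isometric}
\end{align}
\end{lemma}

\begin{proof}
The first bound is clustering. For $0\leq t\leq p$,
$$\tau_t(a')-a'=\int_0^p\tau_{s+t}(a)\big(\tau_t(F_s)-F_{s+t}\big)ds+\Big(\int_p^{p+t}-\int_0^t\Big)F_s\tau_s(a)\,ds.$$
The first term is bounded by (\ref{eq:clock}). The other two have squared norm at most $\int_0^t\omega(F_s)ds\leq2t/p$. This proves (\ref{eq:coherent}). By clustering, up to an error $C\eta$,
$$\|a'\|_2^2=\iint\omega(F_sF_{s'})\Big(\|a\|_2^2-\tfrac12\|\tau_{s'-s}(a)-a\|_2^2\Big)ds\,ds'.$$
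By Lemma \ref{lem:clock}, the probability measure $\omega(F_sF_{s'})\,ds\,ds'$ on $[0,p]^2$ gives mass at most $C\eta$ to $|s-s'|>\eta p$. Indeed, this event requires either that $W$ is outside the annulus, or that $s$ is within $\eta p$ of an endpoint. This proves (\ref{eq:isometric}).
\end{proof}

We use clocks on all dyadic scales, like the digits of a counter. Given a small $\eta$, let
$$p_j:=2^{j-n}\eta^9P,\qquad\eta_j:=\eta\min(j,n+1-j)^{-2},\qquad\lambda_j:=p_j\eta_j^{-8},\qquad j=1,\dots,n.$$
The number $n=O(\log P)$ is fixed by $p_1\in[p_0,2p_0)$, where $p_0$ depends only on $\eta$ and is so large that $p_j\geq\eta_j^{-100}$ for all $j$. Put $d_0:=P$ and $d_j:=d_{j-1}+2p_j+\lambda_j+1$. Place a clock $(W_j,F^j_s)$ of period $p_j$ and accuracy $\eta_j$ in $(d_{j-1}+2p_j,d_j)$. Then
$$\sum_j\eta_j\leq C\eta,\qquad d_n\leq(1+C\eta)P.$$
For $\bs\in\prod_j[0,p_j]$ let $|\bs|:=\sum_js_j$. For a bounded measurable function $a(\cdot)$ with values in $\C(-\infty,P)$, define
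$$m(\bs):=\prod_j\tau_{s_{j+1}+\dots+s_n}(F^j_{s_j}),\qquad\Lambda[a(\cdot)]:=\int m(\bs)\,\tau_{|\bs|}\big(a(|\bs|)\big)\,d\bs.$$
For fixed $\bs$ all the factors have disjoint localizations, and $\int m(\bs)d\bs=1$. So $\Lambda$ is unital and completely positive. On constant functions, where we write $\Lambda(a)$, it is the composition of the $n$ maps of Lemma \ref{lem:onestep}.

\begin{proposition}\label{prop:generator}
There is a centralizing self-adjoint $h\in\C(0,d_n)$, $\|h\|\leq2\pi$, such that
\begin{equation}\label{eq:hcoherent}
\|\tau_t(h)-h\|_2\leq C\eta+o(1),\qquad|t|\leq2\eta^{11}P,
\end{equation}
with the following property. For $\eta P\leq t\leq(1-\eta)P$, the contraction
\begin{equation}\label{eq:zt}
z_t:=\int_{t-|\bs|\in\Sigma}m(\bs)\,\tau_{|\bs|}(u)\,y_t\,\tau_{|\bs|}(u)^*\,d\bs\ \in\ \A(t-L,d_n)
\end{equation}
satisfies $\|e^{ih}y_te^{-ih}-z_t\|_2\approx0$ and $\omega(x_t^*z_t)=\Gamma(x,y)+o(1)$.
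\end{proposition}

\begin{proof}
Let $a\in\C(0,P)$ be a centralizing contraction. We apply (\ref{eq:isometric}) $n$ times. The supremum is $o(1)$ at the first step, because $p_1$ stays bounded. At the $j$-th step it is at most $C\eta_j$, by (\ref{eq:coherent}) for the previous clock. Also $|\omega\Lambda(b)-\omega(b)|\leq C\eta\|b\|$ for all $b\in\C(0,P)$. Hence $\omega(\Lambda(a^*a))-\|\Lambda(a)\|_2^2\leq C\eta+o(1)$. By Stinespring's theorem, for every function $b(\cdot)$ of norm at most one,
\begin{equation}\label{eq:mult}
\|\Lambda[b(\cdot)a]-\Lambda[b(\cdot)]\Lambda(a)\|_2\leq C\sqrt\eta+o(1).
\end{equation}
Moreover $\Lambda(a)$ is centralizing, by (\ref{eq:coherent}) for the last clock and Lemma \ref{lem:tools} $(ii)$.

There is a centralizing self-adjoint $h_0\in\C(0,P)$ with $\|h_0\|\leq2\pi$ and $\|e^{ih_0}-u\|_2=o(1)$. Indeed, let $\vartheta\to0$ with $\delta(u)/\vartheta\to0$, and choose an arc of length $\vartheta$ and of spectral weight at most $\vartheta$ for $u$. Apply to $u$ a branch of the argument, modified on this arc so as to be $C/\vartheta$-Lipschitz, and use Lemma \ref{lem:tools} $(iv)$.

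Put $h:=\Lambda(h_0)$. Then (\ref{eq:hcoherent}) follows from (\ref{eq:coherent}). By (\ref{eq:mult}), Lemma \ref{lem:tools} $(i)$ and induction, $\|\Lambda(h_0^k)-h^k\|_2\approx0$ for every $k$. Therefore $\|\Lambda(u)-e^{ih}\|_2\approx0$.

The function $\tilde y(s):=y_{t-s}$ is in the multiplicative domain of $\Lambda$, and $\Lambda[\tilde y]=y_t$. By (\ref{eq:mult}) with $a=u^*$,
$$\|\Lambda[u\tilde yu^*]-\Lambda(u)\,y_t\,\Lambda(u)^*\|_2\approx0.$$
By (\ref{eq:conj}) we may replace $\Lambda(u)$ by $e^{ih}$ here. The operator $\Lambda[u\tilde yu^*]$ is the integral (\ref{eq:zt}) without the restriction on $\bs$. By clustering for the last clock, and since $\omega(F^n_s)\leq2/p_n$, the measure $\omega(m(\bs))d\bs$ gives mass at most $2|[0,P]\setminus\Sigma|/p_n+o(1)=o(1)$ to the excluded set. By the Kadison-Schwarz inequality, $\|\Lambda[u\tilde yu^*]-z_t\|_2=o(1)$.

Finally $m(\bs)$ is localized to the right of $P$, and $\int\|m(\bs)\|d\bs\leq\prod_jC/\eta_j=e^{o(P)}$. So clustering over the distance $\eta P/2$, together with (\ref{eq:superblock}), gives the last assertion.
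\end{proof}

%%%
\section{The interaction}\label{sec:proof}
%%%

Take one more clock $(W,F_s)$, localized to the right of $10P$ and starting there. Its accuracy is $\eta':=\eta^{11}$ and its period is $p:=d_n+\eta P$. We define
$$V':=F_0\,h.$$
This is a local self-adjoint operator, and $\|V'\|\leq C/(\eta'P)=o(1)$. Heuristically, it applies $e^{ih}$ once per period, each time to a fresh block of the line. Write $\bar x:=x_{-2P}$, $\bar y:=y_{-2P}$, let $I:=[(2+\eta)P,(3-\eta)P]$, and consider the contraction
$$z:=\int_IF_{-t}\,\tau_{-t}(z_{t-2P})\,dt\ \in\ \A(-2P-L,\infty).$$
It is local, and $\omega(\bar x^*z)-\Gamma(x,y)\approx0$ by clustering and Lemma \ref{lem:clock}. Let $G_t$ be given by (\ref{eq:dyson}) for $V'$. Since $PV'$ is centralizing and $\delta(G_t)\leq|t|\delta(V')$, the $G_t$ are centralizing for $t=O(P)$.

\begin{lemma}\label{lem:gate}
$\|G_{4P}\,\bar y\,G_{4P}^*-z\|_2\approx0$.
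\end{lemma}

\begin{proof}
Let $\tilde G_t$ solve the same equation as $G_t$, with $\tau_{-t}(F_0)$ replaced by $F_{-t}$. It is centralizing too. By Duhamel's formula and (\ref{eq:clock}), $\|G_{4P}-\tilde G_{4P}\|_2\approx0$. By (\ref{eq:conj}) it suffices to treat $\tilde G_{4P}$.

The difference $\tilde G_{4P}\bar y\tilde G_{4P}^*-z$ is of the form $D(W)$, where $\zeta\mapsto D(\zeta)$ takes values in $\C(-\infty,2P)$. This function is bounded by $2$. It is norm Lipschitz and constant outside a compact set, uniformly in $P$. By a partition of unity and clustering,
$$\|D(W)\|_2^2=\int\|D(\zeta)\|_2^2\,d\nu_W(\zeta)+o(1),$$
where $\nu_W$ is the spectral measure of $W$.

For $\zeta$ in the annulus, $t\mapsto F_{-t}(\zeta)$ is a $p$-periodic train of pulses of mass one and width at most $\eta'p$. By Lemma \ref{lem:clock}, outside a set of $\nu_W$-measure $C\eta$, the point $\zeta$ lies in the annulus and one pulse is contained in $I$. No other pulse then meets $I$. Since $p>d_n+\eta'p$, different pulses contribute to $\tilde G_{4P}(\zeta)$ unitaries with disjoint localizations. Only the one coming from the pulse in $I$ can fail to commute with $\bar y$. By (\ref{eq:hcoherent}) and Duhamel's formula, it is within $C\eta+o(1)$ of $\tau_{-t}(e^{ih})$ in $\|\cdot\|_2$, for every $t$ in that pulse. By (\ref{eq:conj}) and Proposition \ref{prop:generator},
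$$\|\tilde G_{4P}(\zeta)\,\bar y\,\tilde G_{4P}(\zeta)^*-\tau_{-t}(z_{t-2P})\|_2\approx0$$
for such $t$. Averaging over the pulse gives $\|D(\zeta)\|_2\approx0$, uniformly in these $\zeta$.
\end{proof}

The operator $z$ still has to cross the region where the last clock is read. We show that it does so undisturbed.

\begin{lemma}\label{lem:gentle}
$\sup_sP\,\|[\tau_s(F_0),z]\|_2=o(1)$.
\end{lemma}

\begin{proof}
Here the constants may depend on $\eta$. By Fourier inversion for $F-1$ and dominated convergence, it suffices to prove $\|\beta(z)-z\|_2=o(1)$. Here $\beta:=\Ad_{e^{iX}}$ and $X:=\re(\zeta\,\tau_s(W))$, with $\zeta\in\CC$ fixed and $s$ arbitrary.

We have $X=q(g)$ with $|g|\leq CP^{-1/2}$, $\|g\|_{L^2}\leq C$ and $\delta(X)\leq CP^{-1/16}$. Since $X$ is a sum of commuting terms, $\beta$ enlarges localization regions by at most $CP^{1/4}$. On an interval $K$ it is implemented by $e^{iX_K}$, where $X_K$ is the sum of the terms whose localization meets $K$, and
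\begin{equation}\label{eq:XK}
\|X_K\|\leq C(|K|+P^{1/4})P^{-1/2},\qquad\|X_K\|_2^2\leq C(|K|+P^{1/4})/P.
\end{equation}
The operator $z$ is built from translates of the operators $uy_tu^*$, $t\in\Sigma$, by integrating successively against translates of the clocks $1,\dots,n$, and then against the last clock. We follow this construction.

If $b$ is one of the initial operators, it is localized in an interval $K$ of length $2L=o(P)$. By (\ref{eq:XK}), $\|e^{iX_K}-1\|_2=o(1)$. So (\ref{eq:conj}), applied to a translate of $u$ and to its product with $e^{iX_K}$, gives $\|\beta(b)-b\|_2=o(1)$.

Next we integrate at once over all the clocks with $p_j\leq P^{1/3}$, keeping the other variables fixed. The result is $D=\int m'(\bs)b(\bs)\,d\bs$, where each $b(\bs)$ is an initial operator or zero, $m'\geq0$ and $\int m'=1$. All the $m'(\bs)$ are localized in one interval $K'$ of length at most $P^{2/5}$, at distance at least $\eta P/2$ from the $b(\bs)$. By (\ref{eq:XK}), $\|X_{K'}\|=o(1)$. By the Kadison-Schwarz inequality and clustering,
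$$\|\beta(D)-D\|_2^2\leq\int\omega\big(m'(\bs)\,|\beta(b(\bs))-b(\bs)|^2\big)d\bs+o(1)=o(1).$$

Each of the remaining $O(\log P)$ steps has the form $D'=\int F'_sD(s)\,ds$. Here $(W',F'_s)$ is a clock of period $p'>P^{1/3}$ and accuracy at least $(C\log P)^{-2}$, and the $D(s)$ are contractions localized to its left, at distance at least $p'$. Then
$$\beta(D')-D'=\int\beta(D(s))\big(\beta(F'_s)-F'_s\big)ds+\int F'_s\big(\beta(D(s))-D(s)\big)ds.$$
By Kadison-Schwarz and clustering, the second term has $\|\cdot\|_2$-norm at most $\sup_s\|\beta(D(s))-D(s)\|_2+C/P$. To bound the first term, write $W'=q(g')$. By locality,
$$[X,W']=\int_{-1}^1ds\int g(t)g'(t+s)\,\tau_t\big([q,\tau_s(q)]\big)dt.$$
Thus $\|[X,W']\|\leq C$, and by (\ref{eq:smear}) this operator is within $CP^{-1/2}$ of its expectation value in $\|\cdot\|_2$. The expectation value has modulus at most $(\|W'\|_2+\|W'^*\|_2)\,\delta(X)$. Now
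$$\beta(W')-W'=i\int_0^1e^{i\theta X}[X,W']e^{-i\theta X}d\theta,$$
so Lemma \ref{lem:tools} gives $\|\beta(W')-W'\|_2\leq CP^{-1/16}$. By Lemma \ref{lem:tools} $(iv)$ and $\delta(W')\leq CP^{-1/48}$, the first term is at most $C(\log P)^6P^{-1/48}$. These errors add up to $o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:density}]
Choose $t_2=O(P)$ such that $\tau_{t_2}(z)$ lies to the right of $V'$. For $t\geq4P$ the operator $\tau_{-t}(h)$ lies to the left of $z$. So $P\|[\tau_{-t}(V'),z]\|_2=o(1)$ by Lemma \ref{lem:gentle}. The unitaries $G_{t_2}G_t^*$ are centralizing. Differentiating $\Ad_{G_{t_2}G_t^*}(z)$ with respect to $t\in[4P,t_2]$, we get $\|\Ad_{G_{t_2}G_{4P}^*}(z)-z\|_2=o(1)$. Together with Lemma \ref{lem:gate}, this gives
$$\|\tau^{V'}_{t_2}(\bar y)-\tau_{t_2}(z)\|_2\approx0.$$
For the M{\o}ller morphisms of $V'$ we have $\bar y=\pi_-(\bar y)$ and $\tau_{t_2}(z)=\tau^{V'}_{t_2}(\pi_+(z))$. The state $\omega^{V'}$ is $\tau^{V'}$-invariant and $\|\omega^{V'}-\omega\|=o(1)$. Hence
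$$\|\pi_-(\bar y)-\pi_+(z)\|_{\omega^{V'}}\approx0.$$
Since $z\in\M$, this implies $\|\Phi_{V'}(\bar y)-z\|_2\approx0$ and $\|z\|_2-\|y\|_2\approx0$. By covariance of $\Phi_{V'}$,
$$\|\Phi_{V'}(y)\|_2-\|y\|_2\approx0,\qquad\omega(x^*\Phi_{V'}(y))-\Gamma(x,y)\approx0.$$
The operator $V'$ is the same for all $x\in\mathcal X$, $y\in\mathcal Y$. Taking $\eta$ small, and then $P$ large, proves the first statement.

By Definition \ref{def:transmission}, $U_{\Phi_V}^*$ is obtained from $U_{\Phi_V}$ by exchanging $\{\A\}$ with $\{\B\}$ and $\pi_+$ with $\pi_-$. The latter amounts to reflecting the thermal coordinate, and replacing $\tau_t$ by $\tau_{-t}$ and $V$ by $-V$. Proposition \ref{prop:typeI}, clustering and the properties of $q$ are unaffected by this reflection. Sections \ref{sec:blocks} to \ref{sec:proof} never use the sign in $\sigma^\omega_t=\tau_{-t}$. So the same proof, with clocks taken from $\{\B\}$, gives the second statement.
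\end{proof}

%%%
\section{Entropy and consequences}\label{sec:consequences}
%%%

It remains to prove $(2)\Rightarrow(1)$ in Theorem \ref{thm:main}. The implication already proven reduces this to free fields.

\begin{proposition}\label{prop:monotone}
Let $\{\A\}$, $\{\B\}$ be completely rational. If there is a vacuum preserving embedding of $\B(\RR_+)$ into $\A(\RR_+)$ which intertwines the dilations, then $c_\B\leq c_\A$.
\end{proposition}

\begin{proof}
Let $\ent(\A)$ be the entropy of $\tau_1$ on $(\M,\omega)$ in the sense of \cite{CNT87}. It does not increase on passing to a subalgebra which is invariant under the modular group. Let $\{\mathcal F\}$ be the even part of the complex free fermion. It is a lattice net with $c=1$, and it is completely rational \cite{DoXu06}. The algebra $\mathcal F(\RR_+)^{\otimes N}$ contains $N$ copies of the $U(1)$-current, and is contained in the algebra of $N$ complex fermions.

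In the thermal coordinate, these two systems are quasi-free, and $\tau_1$ is induced by multiplication by $e^{ik}$. The occupation numbers are $n(k)=(e^k-1)^{-1}$, $k>0$, and $n(k)=(e^k+1)^{-1}$, $k\in\RR$, respectively. By \cite{Nes01} the entropy is $\frac N{2\pi}\int s(n(k))\,dk$. Here $s(n)=(1+n)\log(1+n)-n\log n$ for bosons, and $s(n)=-(1-n)\log(1-n)-n\log n$ for fermions. For bosons we need only a lower bound, so we may restrict to $k\geq k_0>0$, where $n(k)$ is bounded, and let $k_0\to0$. Both integrals equal $\pi^2/3$. Hence $\ent(\mathcal F^{\otimes N})=\pi N/6$.

The central charge of a completely rational net is a rational number, by \cite[Sec.\ 9]{KLX05} and \cite{Vaf88}. Choose $m$ such that $mc_\A$ and $mc_\B$ are integers. By $(1)\Rightarrow(2)$ we have $\ent(\A^{\otimes m})=\pi mc_\A/6$, and likewise for $\{\B\}$. The claim follows by monotonicity.
\end{proof}

An isomorphism as in $(2)$ intertwines the modular groups, so the proof of Theorem \ref{thm:main} is complete.

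\begin{corollary}\label{cor:finiteindex}
Let $\{\A\subset\B\}$ be a finite index local extension of a completely rational net. Then $(\A(I),\omega)$ and $(\B(I),\omega)$ are isomorphic for every interval $I$. Neither the $\mu$-index nor the DHR category is an invariant of the pair $(\A(I),\omega)$.
\end{corollary}

\begin{corollary}
If $\{\A\}$ is completely rational and $2c$ is an integer, then $(\A(I),\omega)$ is the tensor product of $2c$ copies of $(\Vir_{1/2}(I),\omega)$. In particular, the vacuum of the Moonshine net \emph{\cite{KaLo06}}, as a bipartite state for $I$ and $I'$, is exactly a product of $48$ Ising vacua.
\end{corollary}

By \cite{OAI26}, Theorem \ref{thm:main} applies to the nets of all simple unitary strongly rational vertex operator algebras with $c>0$.

\begin{remark}
The covariance in Theorem \ref{thm:main} cannot be improved. If $U$ also intertwined the translations, it would identify the algebras of all half-lines. By strong additivity it would then be an isomorphism of nets.
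\end{remark}

\begin{remark}
Complete rationality cannot simply be dropped, and Corollary \ref{cor:finiteindex} fails for the Virasoro subnet when $c>1$. Indeed, on the line $\{\Vir_c\}$ embeds into the $U(1)$-current, preserving the vacuum and the dilations \cite{BSM90}. Hence $\ent(\Vir_c^{\otimes m})\leq\pi m/6$, while a completely rational extension has $\ent(\B^{\otimes m})=\pi mc/6$ whenever $mc$ is an integer.
\end{remark}

%%%
\section{Conclusions}
%%%

A local algebra of a completely rational conformal net, together with its vacuum state, remembers the central charge and nothing else. Consequently two such theories can be joined by an invertible scale invariant boundary exactly when their central charges agree, whatever their common subtheories and superselection sectors.

These boundaries conserve the generator of dilations, but in general not the stress-energy tensor itself. We have not settled the problem, raised in \cite{DeGi18}, of classifying the boundaries which are transparent for a given subnet of infinite index. Nor do we know whether two holomorphic nets with the same central charge always admit a transparent boundary of finite index. It would also be natural to extend Corollary \ref{cor:finiteindex} to discrete extensions of infinite index, such as compact group orbifolds. Lemma \ref{lem:domination} is not available there, and one would have to control the charge carried by a long block, whose fluctuations are unbounded.

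\end{document}
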